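\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\zz{{\bf Z}}
\def\rr{{\bf R}}
\def\cc{{\bf C}}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fm{\mathfrak m}
\def\cU{\mathcal U}
\def\cR{\mathcal R}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\tp{\mathrm{top}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The topological slicing number of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A knot of 4--genus one can require arbitrarily many crossing changes of each sign to become topologically slice. The obstruction, which uses representations into $U(3)$, also disproves the conjecture of Feller, Miller and Pinz\'on-Caicedo on the topological 4--genus of satellite knots.
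\end{abstract}

Does the 4--genus $g_s(K)$ of a knot bound its slicing number $u_s(K)$, the least number of crossing changes that make it slice? Livingston \cite{liv} showed that $g_s(7_4)=1$ and $u_s(7_4)=2$. He also defined $U_s(K)$, the least value of $\max(p,n)$ such that $p$ positive and $n$ negative crossing changes make $K$ slice. He conjectured that $u_s-g_s$ and $U_s-g_s$ are unbounded, and predicted that the first is unbounded already when $g_s=1$.

The obstruction of \cite{liv} applies to locally flat disks, and we will prove these statements in that stronger form. A superscript ``top'' marks the locally flat version of an invariant, which is never larger than the smooth one.

\begin{main}\label{A}
For every $N\ge1$ there is a knot $K\subset S^3$ which bounds a smooth surface of genus one in $B^4$, and for which every locally flat immersed disk in $B^4$ has at least $N$ positive and at least $N$ negative double points. In particular,
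$$g_s(K)=1,\qquad U_s^{\tp}(K)\ge N,\qquad u_s^{\tp}(K)\ge 2N.$$
\end{main}

Further knots with $u_s>g_s$ were found by Murakami and Yasuhara \cite{my}, and knots with $U_s>g_s$ by Owens \cite{ow}. Daemi and Scaduto \cite{ds} used instantons to prove that $U_s-g_s$ is unbounded in the smooth category. That $u_s-g_s$ is unbounded also follows from work of Juh\'asz and Zemke \cite{jz} and, topologically, of Feller and Park \cite{fp}. In these families the 4--genus grows with the gap, and the lower bounds do not exceed $2g_s$. In the topological category $u_s^{\tp}$ is at most twice the 3--sphere genus \cite{fl}, so no knot of small 3--sphere genus can serve in Theorem \ref{A}.

The last section concerns generalized crossing changes, that is, full twists on a collection of strands of which half run in each direction. There we prove the following. The unknot is denoted $U$.

\begin{main}\label{B}
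For every $N\ge 1$ there are a pattern $P$ of winding number one and a knot $J$ such that $P(U)$ is ribbon, $g_s(J)=u_s(J)=1$, and
$$g_s^{\tp}(P(J))\ge N.$$
A single generalized crossing change converts $P(J)$ into a smoothly slice knot.
\end{main}

Feller, Miller and Pinz\'on-Caicedo \cite{fmp} conjectured that $g_s^{\tp}(P(J))\le g_s^{\tp}(P(U))+g_s^{\tp}(J)$ for all $P$ and $J$. They showed that neither Levine--Tristram nor Casson--Gordon signatures could refute this. By Theorem \ref{B} it fails by an arbitrarily large amount.

Double points are told apart from genus as follows. If a surface is obtained by smoothing the double points of a disk, the longitude of its boundary is null-homotopic in its complement. For a general surface of genus one, the longitude is the commutator of two elements that commute with the meridian. A representation can see the difference only if the image of the meridian has a nonabelian centralizer. We therefore use a matrix in $U(3)$ with a repeated eigenvalue.

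The obstruction is a finite-dimensional version of the argument of Fintushel and Stern \cite{fs} that a compact moduli space of positive dimension cannot contain just one reducible. That argument was applied to flat connections by Mati\'c \cite{ma} and Ruberman \cite{ru}. Connections with fixed holonomy around a surface are the subject of \cite{km}. The replacement of isotropic equations by their positive part, which here frees us from a smooth structure, is borrowed from Borisov and Joyce \cite{bj}. For deformations of abelian representations at roots of the Alexander polynomial see \cite{fk}, and for slice knots with nonzero signature at such roots see \cite{le,cl}. No theorem of gauge theory is used. General references are \cite{go} for branched covers, \cite[Section 6.2]{gs} for ribbon surfaces, and \cite{fq} for the topological category.

\section{Background}

Surfaces are compact, connected and oriented, and those in 4--manifolds are proper and locally flat. An immersed disk has finitely many transverse double points and no other singularities. We write $W_b=B^4\,\#\,b\,\overline{\cc P}{}^2$.

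Let $V$ be a Seifert matrix of an oriented link $L$, and let $\omega\neq1$ be a unit complex number. The signature and nullity of $(1-\omega)V+(1-\bar\omega)V^T$ are denoted $\sigma_\omega(L)$ and $\eta_\omega(L)$. We will work with their sum
$$s_\omega(L)=\sigma_\omega(L)+\eta_\omega(L),$$
which is the size of this matrix minus twice the number of its negative eigenvalues. It is additive under connected sum. It changes by one under an oriented band move, since such a move adds one row and column to a suitable Seifert matrix. It vanishes for a slice knot whose Alexander polynomial is nonzero at $\omega$. For a pattern of winding number one, $s_\omega(P(K))=s_\omega(P(U))+s_\omega(K)$; see \cite{lm}.

\begin{theorem}\label{cover}
Let $K$ bound a null-homologous surface $S\subset W_b$ of genus $g$. Let $X$ be the $m$--fold cyclic cover of $W_b$ branched over $S$, let $M=\partial X$, and let $\omega=e^{\pm2\pi i/m}$. On the $\omega$--eigenspaces of the covering transformation in complex cohomology:
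\begin{enumerate}
\item $H^0(M)$ is zero and $H^1(M)$ has dimension $\eta_\omega(K)$.
\item The Euler characteristic of $(X,M)$ is $b+2g$.
\item The signature of $X$ is $\sigma_\omega(K)-b$.
\end{enumerate}
\end{theorem}

These facts are standard and hold for every $m\ge2$. For (1), and for (3) in the case of a pushed-in Seifert surface, see \cite{vi,go}. Statement (2) is the count $\chi(W_b,S^3)-\chi(S,K)$. The general case of (3) follows from additivity and the $G$--signature theorem, which is valid for locally flat branch sets \cite[Section 14B]{wa}.

Now fix $m\ge2$ and $\omega=e^{2\pi i/m}$. Let $G=U(3)$, with the operator norm on matrices. For $\theta\in S^1$ put $D_\theta=\diag(1,\theta,\theta)$, and let $A=D_\omega$. The centralizer of any $D_\theta\neq 1$ is $H=U(1)\times U(2)$. The Lie algebra of $G$ splits as $\fg=\fh\oplus\fm$, where $\fh$ is the Lie algebra of $H$ and $\fm$ consists of the matrices
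$$\xi(z)=\begin{pmatrix}0&-z^*\\ z&0\end{pmatrix},\qquad z\in\cc^2.$$
We have $\Ad(D_\theta)\xi(z)=\xi(\theta z)$. For $c\in G$ near $1$, the two components of $\log c$ are written $c^{\fh}$ and $c^{\fm}$.

A \emph{family} is a real analytic map $u\mapsto c_u\in G$, defined near $0\in\cc^d$, such that $c_{\theta u}=D_\theta c_uD_\theta^{-1}$ for all $\theta\in S^1$. Products and inverses of families are families.

\begin{definition}
Let $F\subset B^4$ be a smooth surface. Take a finite presentation of $\pi=\pi_1(B^4-F)$ in which a meridian $\mu$ is one of the generators. An \emph{approximate representation of dimension $d$} assigns a family to each generator, and so a family $\rho_u(w)$ to each word $w$. We require that $\rho_u(\mu)=A$ for all $u$, and that $\rho_0$ be the abelian representation of $\pi$ sending $\mu$ to $A$. It \emph{detects} $\gamma\in\pi$ if there are $k\ge1$ and $c>0$ such that, for small $u$,
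$$\|\rho_u(\gamma)-1\|\ge c|u|^k\qquad\text{and}\qquad \rho_u(r)=1+O(|u|^{k+1})\ \text{ for every relator } r.$$
\end{definition}

A word that is trivial in $\pi$ is a product of conjugates of relators and their inverses, so its image is $1+O(|u|^{k+1})$. Detection therefore depends only on the conjugacy class of $\gamma$. Here is the obstruction.

\begin{theorem}\label{obstruction}
Let $K$ bound a smooth surface $F\subset B^4$, and let $\gamma$ be a loop in $S^3-K$. Suppose that $\gamma$ is detected by an approximate representation of $\pi_1(B^4-F)$ of dimension $d$. If $K$ bounds a locally flat null-homologous surface $S\subset W_b$ of genus $g$, and $\gamma$ is null-homotopic in $W_b-S$, then
$$d\le 2g+s_\omega(K).$$
\end{theorem}

The next two sections deduce Theorem \ref{A} from this result, which is proved in Section \ref{proof}.

\section{Crossing Changes and Null-Homotopic Curves}

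A sequence of crossing changes from $K$ to a topologically slice knot gives an immersed disk bounded by $K$. It has one double point for each crossing change, with sign determined by the sign of the change. Thus the last assertion of Theorem \ref{A} follows from the first. The two lemmas below supply the surfaces to which Theorem \ref{obstruction} will be applied.

\begin{lemma}\label{smoothing}
Suppose $K$ bounds an immersed disk in $B^4$ with $p$ positive and $b$ negative double points. Then $K$ bounds a null-homologous surface $S\subset W_b$ of genus $p$ in whose complement the longitude of $K$ is null-homotopic.
\end{lemma}

\begin{proof}
Blow up each negative double point. The two sheets meet the exceptional sphere with opposite signs, so the disk remains null-homologous. In a small ball about each positive double point, replace the two sheets by a pushed-in Hopf band. This gives $S$.

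The boundary of a normal disk bundle of $S$ gives a homomorphism $\pi_1(S)\times\zz\to\pi_1(W_b-S)$ taking the second factor onto $\langle\mu\rangle$. The complement of a pushed-in Hopf band in its ball has cyclic fundamental group, generated by a meridian. Hence the cores of the Hopf bands map into $\langle\mu\rangle$. So does their normal closure in $\pi_1(S)$, because $\mu$ is central in the image. Cutting $S$ along these cores leaves a planar surface, so this normal closure contains $\partial S$. The longitude is therefore a power of $\mu$. It is null-homologous and $H_1(W_b-S)=\zz$, so it is trivial.
\end{proof}

\begin{lemma}\label{twist}
Let $\gamma\subset S^3-K$ be an unknot having linking number zero with $K$. One of the two knots $K'$ obtained from $K$ by a full twist along $\gamma$ has the following property: $K$ bounds a null-homologous surface of genus $g_s^{\tp}(K')$ in $W_1$ in whose complement $\gamma$ is null-homotopic.
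\end{lemma}

\begin{proof}
Attach a 2--handle to $S^3\times[0,1]$ along $\gamma\times\{0\}$, with the framing $\pm1$ that makes the result negative definite. The new boundary component is $S^3$, and $K\times\{0\}$ has become $K'$ in it. Fill it with a 4--ball containing a minimal genus surface for $K'$, and add $K\times[0,1]$ to that surface. The result is null-homologous because the linking number is zero, and it misses the core of the handle.
\end{proof}

\section{Results Based on Approximate Representations}\label{examples}

Let $m$ be $6$ or $10$, and let $j$ be $1$ or $2$ respectively. The roots of
$$\Delta_m(t)=1-t+\dots+t^{2j}$$
are the primitive $m$th roots of unity. In the free group on $\mu$ and $\nu$ define
$$\Phi(\nu)=(\nu\mu)^j\nu(\nu\mu)^{-j},\qquad r_m(\mu,\nu)=\Phi(\Phi(\nu))\mu^{-1},$$
$$v=[\nu\mu^{-1},\mu\nu\mu^{-2}],\qquad \ell_m(\mu,\nu)=\prod_{i=0}^{m-1}\mu^iv\mu^{-i}.$$

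\begin{lemma}\label{ribbon}
There is a ribbon disk whose complement has group $\langle\mu,\nu\mid r_m\rangle$, with $\mu$ and $\nu$ meridians, and whose boundary $R_m$ has Alexander polynomial $\Delta_m^4$. It can be chosen so that $s_\omega$ vanishes on $R_m$. It can instead be chosen so that $s_\omega$ vanishes on the mirror image of $R_m$.
\end{lemma}

\begin{proof}
The relation has the form $w\nu w^{-1}=\mu$. It is realized by joining the components of a two-component unlink with a band whose core follows $w$. The abelianized Fox derivative of $\Phi(\nu)$ with respect to $\nu$ is $\Delta_m$. By the chain rule the disk has Alexander polynomial $\Delta_m^2$, so its boundary has Alexander polynomial $\Delta_m(t)^2\Delta_m(t^{-1})^2$. None of this changes if full twists are added to the band.

Choose a Seifert surface for the unlink that meets the band only at its ends. Together with the band it forms a Seifert surface for $R_m$, whose Hermitian matrix has one more row and column. A full twist changes only the new diagonal entry, and does so by $\pm|1-\omega|^2$. When that entry is sufficiently negative there is one more negative eigenvalue than for the unlink. The unlink has $s_\omega=1$, so then $s_\omega(R_m)=0$. Twisting in the other direction gives the last statement.
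\end{proof}

For $z\in\cc^2$ let $B(z)=\sqrt{-1}\,\diag(-|z|^2,zz^*)\in\fh$. Put $\kappa=2m\,|1-\omega|^2\,\mathrm{Im}\,\omega>0$.

\begin{lemma}\label{family}
Let $A_u$ be a family in $H$ with $A_0=A$, and let $z=z(u)$ be a complex linear map $\cc^d\to\cc^2$. There is a family $N_u$ with $N_0=A$ such that:
\begin{enumerate}
\item $r_m(A_u,N_u)=1+O(|u|^5)$.
\item $\ell_m(A_u,N_u)=h_u+O(|u|^5)$, where $h_u$ is a family in $H$ and $h_u=1+\kappa B(z)+O(|u|^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_u$ be any family with $c_0=1$. Taking $\theta=-1$ shows that the Taylor terms of $\log c_u$ of even degree lie in $\fh$, and those of odd degree lie in $\fm$. We refer to this as parity. It implies that $A_u=A+O(|u|^2)$.

For $a\in H$ near $A$ and $c\in G$ near $1$, put
$$T_a(c)=(cac^{-1}a)^j\,c\,a^{-2j}.$$
If $\mu=a$ and $\nu=cac^{-1}$, then $\Phi(\nu)=T_a(c)\,a\,T_a(c)^{-1}$. The map $T_a$ fixes $1$, preserves $H$, and commutes with conjugation by $D_\theta$. The derivative of $T_A$ at $1$ is $\Delta_m(\Ad A)$, which is the identity on $\fh$ and zero on $\fm$. Since $T_a(c)^{\fm}$ vanishes whenever $c^{\fm}$ does, it follows that
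\begin{equation}\label{contract}
\|T_a(c)^{\fm}\|\le C\,(\|c-1\|+\|a-A\|)\,\|c^{\fm}\|.
\end{equation}

Write $T=T_{A_u}$. By the implicit function theorem there is a unique small $X_u\in\fh$, analytic in $u$, such that $c_u=\exp(\xi(z)+X_u)$ satisfies $T(T(c_u))^{\fh}=0$. By uniqueness $X_{\theta u}=X_u$, so $c_u$ is a family. Set $N_u=c_uA_uc_u^{-1}$.

By (\ref{contract}) and parity, $T(c_u)^{\fm}=O(|u|^3)$ and $T(c_u)=1+O(|u|^2)$. A second application of (\ref{contract}) gives $T(T(c_u))^{\fm}=O(|u|^5)$. Thus $T(T(c_u))=1+O(|u|^5)$, which proves (1).

Let $w=(1-\omega)z$. To first order the images of $\nu\mu^{-1}$ and $\mu\nu\mu^{-2}$ are $1+\xi(w)$ and $1+\xi(\omega w)$. The logarithm of the image of $v$ is therefore $Y_2+Y_3+O(|u|^4)$, where $Y_3\in\fm$ is cubic and
$$Y_2=[\xi(w),\xi(\omega w)]=(\omega-\bar\omega)\diag(-|w|^2,ww^*)=\frac{\kappa}{m}B(z).$$
Conjugation by $A_u^i$ changes this to $Y_2+\Ad(A)^iY_3+O(|u|^4)$. The cubic terms cancel in the product over $i$, because $\sum_i\omega^i=0$. So the logarithm of $\ell_m(A_u,N_u)$ is $\kappa B(z)+O(|u|^4)$, and by parity its $\fm$--component is $O(|u|^5)$. Let $h_u$ be the exponential of its $\fh$--component.
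\end{proof}

Let $e=(1,0)$ and $e'=(1,1)$ in $\cc^2$. Apply the lemma with $z=u_ie$ for $i=1,\dots,d$, and multiply the resulting families $h_u$. This gives a family $x_u$ in $H$. Using $z=u_ie'$, and possibly a different $A_u$, gives a family $y_u$ in $H$. They satisfy
$$x_u=1+\kappa|u|^2B(e)+O(|u|^4),\qquad y_u=1+\kappa|u|^2B(e')+O(|u|^4).$$
Their commutator in $G$ is
\begin{equation}\label{commutator}
[x_u,y_u]=1+\kappa^2|u|^4\bigl(B(e)B(e')-B(e')B(e)\bigr)+O(|u|^6).
\end{equation}
The matrix in parentheses is nonzero, since $e$ and $e'$ are neither parallel nor orthogonal.

\begin{proof}[Proof of Theorem \ref{A}]
Let $d=2N+2$ and $\omega_m=e^{2\pi i/m}$. Choose $R_6$ so that $s_{\omega_6}$ vanishes on it, and $R_{10}$ so that $s_{\omega_{10}}$ vanishes on its mirror image. Let $R$ be the connected sum of $2d$ copies of each. It bounds a ribbon disk whose group has generators
$$\mu,\quad \nu_{m,i},\quad \nu'_{m,i}\qquad(m=6,10;\ \ i=1,\dots,d)$$
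and relators $r_m(\mu,\nu_{m,i})$ and $r_m(\mu,\nu'_{m,i})$. Put
$$x=\prod_{m}\prod_i\ell_m(\mu,\nu_{m,i}),\qquad y=\prod_{m}\prod_i\ell_m(\mu,\nu'_{m,i}).$$

The group of $R$ maps onto the group of the disk. We can therefore attach two disjoint oriented bands to $R$ whose cores represent $x$ and $y$, and whose four feet alternate along a short arc of $R$ with meridian $\mu$. The result is a smooth ribbon surface $F$ of genus one, bounded by a knot $K$. Its group is obtained by adding the relators $[x,\mu]$ and $[y,\mu]$. A push-off of $F$ takes the two standard generators of $\pi_1(F)$ to $x$ and $y$, up to powers of $\mu$. Hence the longitude of $K$ is conjugate to $[x,y]^{\pm1}$ in $\pi_1(B^4-F)$.

Take $m=6$. Send $\mu$ and all the generators with index $10$ to $A$. Send $\nu_{6,i}$ and $\nu'_{6,i}$ to the families given by Lemma \ref{family} with $A_u=A$, and with $z=u_ie$ and $z=u_ie'$ respectively. The images of the words $r_{10}$ and $\ell_{10}$ are exactly $1$. Up to $O(|u|^5)$, the images of $x$ and $y$ are $x_u$ and $y_u$, which commute with $A$. So every relator has image $1+O(|u|^5)$. By (\ref{commutator}) the longitude is detected, with $k=4$.

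Since $R_{10}$ is slice and $\Delta_{10}(\omega_6)\ne0$, we have $s_{\omega_6}(R)=0$. The two band moves then give $s_{\omega_6}(K)\le2$. If $K$ bounds an immersed disk with $p$ positive double points, Lemma \ref{smoothing} and Theorem \ref{obstruction} give $d\le2p+2$. Thus $p\ge N$.

The same argument applies to the mirror image of $K$, with the roles of $6$ and $10$ exchanged. It shows that the disk also has at least $N$ negative double points.
\end{proof}

\section{Connections on the Cyclic Branched Cover}\label{proof}

This section is devoted to Theorem \ref{obstruction}, whose hypotheses we assume throughout. We first set up notation and prove four lemmas.

Write $W=W_b$. Let $X$ and $X'$ be the $m$--fold cyclic covers of $W$ and $B^4$ branched over $S$ and $F$. They have the same boundary $M$. Let $Y=X\cup_M-X'$, and let $\tau$ be the covering transformation determined by $\mu$.

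The surface $S$ has a normal disk bundle \cite[Section 9.3]{fq}. Its exterior is a compact 4--manifold, and so by \cite{we} is homotopy equivalent, relative to its triangulated boundary, to a finite simplicial complex. Replace the exterior by that complex without changing notation. This does not affect fundamental groups, cup products, or Poincar\'e duality with local coefficients, in the base or in the cover. Now $W\cup B^4$ is a finite simplicial complex in which $W$ and $B^4$ are subcomplexes, and after subdivision $S\cup F$ is a full subcomplex. Order its vertices, and lift the triangulation to $Y$. The vertices of each simplex of $Y$ are then ordered compatibly with $\tau$. Each simplex is either fixed pointwise or lies in a free orbit.

A \emph{connection} assigns an element $a_e\in G$ to each oriented edge, with the inverse element assigned to the reversed edge. It is \emph{equivariant} if $a_{\tau e}=Aa_eA^{-1}$ for all $e$. Its \emph{curvature} is the $\fg$--valued function on triangles
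$$\Omega(a)(012)=\log(a_{01}a_{12}a_{02}^{-1}),$$
defined when all these products are at distance less than $1$ from the identity. The connection is \emph{flat} if $\Omega(a)=0$.

Fix an invariant inner product on $\fg$ and a fundamental cycle $\sum n_\sigma\sigma$ of $Y$. For a $\fg$--valued function $\phi$ on triangles, put
\begin{align*}
(\delta_a\phi)(0123)&=\Ad(a_{01})\phi(123)-\phi(023)+\phi(013)-\phi(012),\\
q_a(\phi)&=\sum_{\sigma=(01234)} n_\sigma\,\langle\phi(012),\Ad(a_{02})\phi(234)\rangle.
\end{align*}
A flat connection $a$ defines a local system $\fg_a$. In that case $\delta_a$ is the coboundary operator, and $q_a$ is the cup square evaluated on the fundamental cycle.

\begin{lemma}\label{isotropy}
Let $a(t)$ be an analytic arc of connections with $a=a(0)$ flat, and suppose that $\Omega(a(t))=t^l\phi+O(t^{l+1})$ with $l\ge1$. Then $\delta_a\phi=0$ and $q_a(\phi)=0$.
\end{lemma}

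\begin{proof}
We use piecewise smooth forms on $Y$ with values in $\fg_a$, writing $d$ for the flat covariant derivative. By the simplicial de Rham theorem \cite{su}, integration over simplices is a surjective chain map $I$ to simplicial cochains, and it induces an isomorphism on cohomology that respects products. In particular its kernel is acyclic.

Consider 1--forms $\alpha=t\alpha_1+\dots+t^l\alpha_l$, with curvature $d\alpha+\frac12[\alpha\wedge\alpha]$. Suppose that, for some $1\le i\le l$, the curvature vanishes modulo $t^i$ and the holonomies of $d+\alpha$ along edges agree with $a(t)$ modulo $t^i$. For $i=1$ we can take $\alpha=0$. Since $I$ is onto, we can add a multiple of $t^i$ to $\alpha$ so that the holonomies agree modulo $t^{i+1}$.

The curvature is now $t^i\Psi+O(t^{i+1})$, and $d\Psi=0$ by the Bianchi identity. Over a triangle the connection can be trivialized modulo $t^i$. Stokes' theorem then shows that $I(\Psi)$ is the coefficient of $t^i$ in $\Omega(a(t))$, up to a universal sign. If $i<l$ this coefficient is zero, so $\Psi=d\zeta$ with $I(\zeta)=0$. Subtracting $t^i\zeta$ from $\alpha$ completes the inductive step.

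When $i=l$ we have $I(\Psi)=\pm\phi$, so $\phi$ is a cocycle. The wedge square of the curvature, formed with the inner product, is the exterior derivative of the Chern--Simons form $\langle\alpha\wedge d\alpha\rangle+\frac13\langle\alpha\wedge[\alpha\wedge\alpha]\rangle$. Its coefficient of $t^{2l}$ is $\langle\Psi\wedge\Psi\rangle$, which is therefore exact.
\end{proof}

Since $\gamma$ is null-homotopic in $W-S$, it lifts to a loop in $M$ that is null-homotopic in $X$. Let $\tilde\gamma$ be an edge loop in $M$ homotopic to this lift. Let $k$ be as in the definition of detection.

\begin{lemma}\label{half}
There are families $a'_e(u)$, one for each edge of $X'$, which form an equivariant connection $a'(u)$ on $X'$ with $a'(0)=1$. Its curvature is $O(|u|^{k+1})$. For small $u$, its holonomy around $\tilde\gamma$ is at distance at least $c'|u|^k$ from $1$, for some $c'>0$.
\end{lemma}

\begin{proof}
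Let $\Gamma$ be the quotient of $\pi_1(B^4-F)$ by the normal closure of $\mu^m$. It acts on the universal cover of $X'$, and $\pi_1(X')$ is the kernel of $\Gamma\to\zz/m$. The stabilizer of a vertex lying over $F$ is conjugate to $\langle\mu\rangle$. We can therefore choose a lift $\tilde v$ of each vertex $v$ of $X'$ so that the lift of $\tau v$ is $\mu\tilde v$.

If $e$ runs from $v$ to $w$, its lift starting at $\tilde v$ ends at $\gamma_e\tilde w$ for some $\gamma_e\in\pi_1(X')$. We have $\gamma_{\tau e}=\mu\gamma_e\mu^{-1}$. The product of the $\gamma_e$ around a triangle is $1$, and their product around $\tilde\gamma$ is conjugate to $\gamma$ in $\Gamma$. Since $A^m=1$, two words that are equal in $\Gamma$ have the same image under $\rho_u$ up to $O(|u|^{k+1})$.

For one edge $e$ in each orbit choose a word $w_e$ representing $\gamma_e$. Then $\rho_0(w_e)=1$. If the orbit is free, set $a'_e=\rho_u(w_e)$ and extend equivariantly. If $e$ is fixed, then $\gamma_e$ commutes with $\mu$, so $\rho_u(w_e)^{\fm}=O(|u|^{k+1})$. In this case set $a'_e=\exp(\rho_u(w_e)^{\fh})$. On every edge, $a'_e$ agrees up to $O(|u|^{k+1})$ with the image of a word for $\gamma_e$. Both estimates follow.
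\end{proof}

Let $C^i$ be the space of $\fg$--valued functions on the $i$--simplices of $Y$ that vanish on $X'$ and satisfy $\phi(\tau\sigma)=\Ad(A)\phi(\sigma)$. Give it the inner product induced from $\fg$, and let $c_i$ be its dimension. From now on all dimensions are real.

Choose a forest $\cT$ of edges of $W$ that joins each vertex outside $S^3$ to $S^3$ by a unique path, with the path lying in $S$ if the vertex does. Let $\cU$ be the set of pairs $(u,a)$, where $u$ lies in a small open ball about $0$ and $a$ is an equivariant connection on $Y$ such that:
\begin{itemize}
\item $a=a'(u)$ on $X'$;
\item $a=1$ on the edges lying over $\cT$;
\item the curvature of $a$ is defined.
\end{itemize}
Each remaining free orbit of edges contributes a variable in $G$, and each remaining fixed edge a variable in $H$. The edges of $\cT$ correspond to the vertices outside $S^3$, with those in $S$ corresponding to each other. Thus $\cU$ is an analytic manifold, and
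\begin{equation}\label{dimension}
\dim\cU=2d+c_1-c_0.
\end{equation}

The circle acts on $\cU$, multiplying $u$ by $\theta$ and conjugating $a$ by $D_\theta$. The action is free away from its fixed set. It also acts on each $C^i$, and all our constructions are equivariant.

Write the curvature as $\Omega=\Omega'+f$, where $\Omega'$ is its restriction to $X'$ and $f\colon\cU\to C^2$ is the remainder. Since $\tilde\gamma$ is null-homotopic in $X$, the holonomy around it is a product of a fixed number of conjugates of holonomies around triangles. Lemma \ref{half} gives $c'|u|^k\le C(|f|+|u|^{k+1})$. After shrinking the ball and enlarging $C$, we have throughout $\cU$
\begin{equation}\label{estimate}
|u|^k\le C|f|\qquad\text{and}\qquad|\Omega'|\le C\,|u|\,|f|.
\end{equation}

So $\cR=f^{-1}(0)$ lies over $u=0$. It consists of the flat equivariant connections that equal $1$ on $X'$ and over $\cT$, and it is a compact real algebraic set. A point of $\cR$ fixed by the circle takes values in $H$. It is then $\tau$--invariant and descends to a flat connection on $W$, equal to $1$ on $S^3\cup\cT$. As $W$ is simply connected, the only such point is the trivial connection, which we denote by $o$.

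For $a\in\cR$ let $Z_a\subset C^2$ be the kernel of $\delta_a$. Let $h^+$ and $h^-$ be the dimensions of maximal positive and negative definite subspaces for $q_a$ on $Z_a$. Put
$$r^\pm(a)=c_2-\dim Z_a+h^\pm.$$

\begin{lemma}\label{count}
The sum $r^++r^-$ is constant on $\cR$, and
$$\dim\cU-\bigl(c_2-r^-(o)\bigr)=2\bigl(d-2g-s_\omega(K)\bigr).$$
\end{lemma}

\begin{proof}
Here $H^i$ denotes the part of cohomology with coefficients in $\fg_a$ that is invariant under $\tau$, which acts on the coefficients through $\Ad(A)$. Its dimension is $h^i$. Poincar\'e duality holds for these groups, and the complex $C^*$ computes $H^*(X,M)$. Let $\chi=\sum(-1)^ic_i$ and $n=h^2(X,M)-h^1(X,M)$. Then
$$\dim Z_a=c_1-c_0+n,\qquad \chi=n-h^1(X)+h^0(X),$$
the second equation by duality. The form $q_a$ induces the intersection form on $H^2(X,M)$, so $h^++h^-$ is the rank of $H^2(X,M)\to H^2(X)$. The exact sequence of the pair, cut off at this map, gives
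$$h^0(X)-h^0(M)-h^1(X)+h^1(M)-n+h^++h^-=0.$$
Hence $2n=\beta+h^++h^-$, where $\beta=\chi+h^1(M)-h^0(M)$. The number $\beta$ does not depend on $a$, because $a=1$ on $M$. Therefore
$$r^\pm(a)=c_2-c_1+c_0-\tfrac12\beta\pm\tfrac12(h^+-h^-),$$
and the first claim follows. By (\ref{dimension}), the left side of the second claim is $2d-\frac12(\beta+h^+-h^-)$.

At $o$ everything splits according to $\fg=\fh\oplus\fm$. The $\fh$--part consists of five copies of the real cochain complex of $(W,S^3)$. Each has Euler characteristic $1+b$, has $h^1-h^0=-1$ on the boundary, and has signature $-b$. So it contributes $0$ to $\beta+h^+-h^-$. The $\fm$--part consists of two copies of a complex eigenspace as in Theorem \ref{cover}. It contributes
$$4\bigl((b+2g)+\eta_\omega(K)+(\sigma_\omega(K)-b)\bigr)=4\bigl(2g+s_\omega(K)\bigr).$$
This proves the second claim.
\end{proof}

\begin{lemma}\label{parity}
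Let the circle act smoothly on a connected manifold $\cU_0$, freely away from its fixed set. Let $s$ be a smooth equivariant section of an equivariant vector bundle $E$. Suppose that $s^{-1}(0)$ is compact and contains exactly one fixed point $o$. Suppose also that the nontrivial summands of $E_o$ have weight one, and that $ds_o$ is an isomorphism between the fixed subspaces of $T_o\cU_0$ and $E_o$. Then $\dim\cU_0\le\operatorname{rank}E$.
\end{lemma}

\begin{proof}
The difference $\dim\cU_0-\operatorname{rank}E$ is an even number $2n$. Suppose $n>0$. On the nontrivial summands $ds_o$ is complex linear. We can make it onto by adding to $s$, in an equivariant chart, a complex linear map of these summands multiplied by an invariant cutoff function. This does not change $s$ on the fixed set.

Now $s$ is transverse to zero near $o$, and the action is free at all other zeros. A compactly supported perturbation, chosen on the quotient of the free part, makes $s$ transverse to zero everywhere. The zero set is then a closed $2n$--manifold on which the circle acts freely except at $o$. Remove an invariant ball about $o$ and divide by the action. We obtain a compact manifold with boundary $\cc P^{n-1}$ over which the Hopf bundle extends. This is impossible, since $w_2^{n-1}$ of the Hopf bundle is nonzero on the mod 2 fundamental class of $\cc P^{n-1}$.
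\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
For $\epsilon>0$ and $(u,a)\in\cU$, define a quadratic form on $C^2$ by
$$Q^\epsilon_a(\phi)=q_a(\phi)+\epsilon|\phi|^2-\epsilon^{-1}|\delta_a\phi|^2.$$
It decreases as $\epsilon$ decreases. We will apply Lemma \ref{parity} to the component of $f$ in the positive eigenspaces of this form.

\smallskip
\noindent\emph{The bundle.} Let $a\in\cR$. A subspace on which $Q^\epsilon_a\le0$ meets $Z_a$ in a subspace on which $q_a$ is negative definite, so its dimension is at most $r^-(a)$. Conversely, take the sum of a maximal negative definite subspace of $Z_a$ and a complement of $Z_a$ in $C^2$. It has dimension $r^-(a)$, and $Q^\epsilon_a$ is negative definite on it for small $\epsilon$. Definiteness on a fixed subspace persists at nearby connections. Hence $r^-$ is lower semicontinuous on $\cR$. Replacing $q$ by $-q$ shows the same for $r^+$. By Lemma \ref{count}, both are locally constant.

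Let $\cR_0$ be the component of $\cR$ containing $o$. It is compact, and it is open in $\cR$. By compactness there is a single $\epsilon$ such that $Q^\epsilon_a$ has at least $r^-(o)$ negative eigenvalues for every $a\in\cR_0$. By the upper bound above, all its other eigenvalues are positive. Fix this $\epsilon$ and drop it from the notation. Over a connected invariant neighborhood $\cU_0$ of $\cR_0$ that misses the rest of $\cR$, the negative and positive eigenspaces of $Q$ form smooth equivariant bundles $\cN$ and $E$, with
$$\operatorname{rank}E=c_2-r^-(o).$$
Let $s$ be the orthogonal projection of $f$ to $E$.

\smallskip
\noindent\emph{The zero set.} A zero of $s$ outside $\cR_0$ belongs to the semianalytic set
$$\{(u,a)\in\cU : f\ne0,\ Q_a(f)\le0\}.$$
Suppose that the closure of this set contains a point $a\in\cR_0$. By the curve selection lemma \cite{lo}, there is an analytic arc that starts at $a$ and lies in the set for $t>0$. Along it, $f=t^l\phi+O(t^{l+1})$ with $l\geq 1$, $\phi\ne0$ and $Q_a(\phi)\le0$.

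By (\ref{estimate}), $\Omega'=O(t^{l+1})$ along the arc. So $t^l\phi$ is the leading term of the whole curvature. Lemma \ref{isotropy} gives $Q_a(\phi)=\epsilon|\phi|^2>0$, a contradiction. After shrinking $\cU_0$ we therefore have $s^{-1}(0)=\cR_0$. This set is compact, and $o$ is its only fixed point.

\smallskip
\noindent\emph{The fixed point.} The fixed subspace of $T_o\cU$ consists of the $\fh$--valued 1--cochains on $(W,S^3)$ that vanish on $\cT$. These form a complement to the coboundaries. On them $df_o$ is the coboundary operator. Since $H^1(W,S^3;\rr)=0$, it maps them isomorphically onto the space $\mathcal B$ of $\fh$--valued 2--coboundaries. The form $q_o$ vanishes on $\mathcal B$, so $Q_o$ is positive definite there, and $\mathcal B\cap\cN_o=0$.

The upper bound on the dimension of a negative subspace applies separately to the $\fh$--part and the $\fm$--part of $C^2$. It is attained by $\cN_o$ in total, and so is attained in each part. Because $W$ is negative definite, the bound for the $\fh$--part is the codimension of $\mathcal B$ in that part. It follows that $\mathcal B$ projects isomorphically onto the fixed subspace of $E_o$. The other summands of $E_o$ lie in the $\fm$--part and have weight one.

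Lemma \ref{parity} now gives $\dim\cU\le c_2-r^-(o)$. By Lemma \ref{count}, this says that $d\le2g+s_\omega(K)$.
\end{proof}

\section{Extensions}

\noindent{\bf Generalized twisting and satellites.}\quad A knot that is one generalized crossing change from the unknot has topological 4--genus at most one \cite{mc}. Theorem \ref{B} shows that there is no bound at all when the unknot is replaced by a slice knot. In the proof, the meridian of the companion has an image with three distinct eigenvalues, which allows an ordinary crossing circle of the companion to be detected.

\begin{proof}[Proof of Theorem \ref{B}]
Let $m=6$ and $d=2N$. Let $R$ be the connected sum of $d$ copies of $R_6$, chosen with $s_\omega(R_6)=0$. It bounds a ribbon disk with group
$$\Pi=\langle\mu,\nu_1,\dots,\nu_d\mid r_6(\mu,\nu_i)\rangle.$$
Put $x=\prod_i\ell_6(\mu,\nu_i)$. Represent $\mu x$ by a curve in $S^3-R$, and make that curve unknotted in $S^3$ by changing crossings with itself. Its exterior is a solid torus containing $R$, and this is the pattern $P$. Since $x$ is null-homologous, $P$ has winding number one. Also $P(U)=R$.

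Let $K=P(R)$, so that $s_\omega(K)=0$. The ribbon disk for the companion gives a concordance from $P(R)$ to $P(U)$. Capping this with the ribbon disk for $P(U)$ gives a smooth disk $F$ bounded by $K$. Up to homotopy, its exterior is the union of the two disk exteriors, with the meridian of the companion identified with the axis of the pattern. Using primes for the companion,
$$\pi_1(B^4-F)=\langle\mu,\nu_i,\mu',\nu'_i\mid r_6(\mu,\nu_i),\ r_6(\mu',\nu'_i),\ \mu'=\mu x\rangle.$$

Put $y=\prod_i\ell_6(\mu',\nu'_i)$. The element $[\mu',y]$ is a product of two oppositely oriented meridians of the companion. So it is represented by the boundary $\gamma$ of an embedded disk that meets the companion in two points of opposite sign.

Send $\mu$ to $A$, and send $\nu_i$ to the family of Lemma \ref{family} with $A_u=A$ and $z=u_ie$. The image of $x$ is $x_u+O(|u|^5)$. Send $\mu'$ to $Ax_u$, which is a family in $H$. Send $\nu'_i$ to the family of Lemma \ref{family} with $A_u=Ax_u$ and $z=u_ie'$. Every relator then has image $1+O(|u|^5)$. Since $A$ is central in $H$, the image of $\gamma$ is
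$$[Ax_u,y_u]+O(|u|^5)=[x_u,y_u]+O(|u|^5).$$
By (\ref{commutator}), $\gamma$ is detected.

Twist along $\gamma$ in the direction given by Lemma \ref{twist}. This changes the companion $R$ into a knot $J$ by one crossing change. It preserves the framing of the companion, because the linking number is zero. So it changes the slice knot $K$ into $P(J)$, by one generalized crossing change. Lemma \ref{twist} and Theorem \ref{obstruction} give
$$2N=d\le2\,g_s^{\tp}(P(J)).$$
In particular $P(J)$ is not slice. Hence neither is $J$, and $g_s(J)=u_s(J)=1$.
\end{proof}

By \cite[Theorem 2.1]{cfhh}, if $P$ has winding number one and $P(U)$ is slice, then the zero surgeries on $J$ and $P(J)$ are homology cobordant, preserving the homology class of the meridian. So two knots with smoothly homology cobordant zero surgeries can have topological 4--genera equal to $1$ and at least $N$.

The patterns above were built so that their own groups carry large approximate representations. The construction says nothing about simpler patterns, such as cables.

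\medskip
\noindent{\bf Question}\quad Is $g_s^{\tp}(P(J))\le g_s^{\tp}(J)$ whenever $P(U)$ is the unknot?

\begin{thebibliography}{99}

\bibitem{bj} D. Borisov, D. Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017).

\bibitem{cl} J. C. Cha, C. Livingston, \emph{Knot signature functions are independent}, Proc. Amer. Math. Soc. 132 (2004).

\bibitem{cfhh} T. Cochran, B. Franklin, M. Hedden, P. Horn, \emph{Knot concordance and homology cobordism}, Proc. Amer. Math. Soc. 141 (2013); arXiv:1102.5730.

\bibitem{ds} A. Daemi, C. Scaduto, \emph{Chern--Simons functional, singular instantons, and the four-dimensional clasp number}, J. Eur. Math. Soc. 26 (2024); arXiv:2007.13160.

\bibitem{fl} P. Feller, L. Lewark, \emph{On classical upper bounds for slice genera}, Selecta Math. 24 (2018).

\bibitem{fmp} P. Feller, A. N. Miller, J. Pinz\'on-Caicedo, \emph{The topological slice genus of satellite knots}, Algebr. Geom. Topol. 22 (2022).

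\bibitem{fp} P. Feller, J. Park, \emph{A note on the four-dimensional clasp number of knots}, Math. Proc. Cambridge Philos. Soc. 173 (2022).

\bibitem{fs} R. Fintushel, R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).

\bibitem{fq} M. Freedman, F. Quinn, \emph{Topology of 4--manifolds}, Princeton University Press (1990).

\bibitem{fk} C. Frohman, E. Klassen, \emph{Deforming representations of knot groups in $SU(2)$}, Comment. Math. Helv. 66 (1991).

\bibitem{gs} R. Gompf, A. Stipsicz, \emph{4--manifolds and Kirby calculus}, Amer. Math. Soc. (1999).

\bibitem{go} C. McA. Gordon, \emph{Some aspects of classical knot theory}, Lecture Notes in Math. 685, Springer (1978).

\bibitem{jz} A. Juh\'asz, I. Zemke, \emph{New Heegaard Floer slice genus and clasp number bounds}, arXiv:2007.07106.

\bibitem{km} P. Kronheimer, T. Mrowka, \emph{Gauge theory for embedded surfaces, I}, Topology 32 (1993).

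\bibitem{le} J. Levine, \emph{Metabolic and hyperbolic forms from knot theory}, J. Pure Appl. Algebra 58 (1989).

\bibitem{liv} C. Livingston, \emph{The slicing number of a knot}, Algebr. Geom. Topol. 2 (2002), 1051--1060.

\bibitem{lm} C. Livingston, P. Melvin, \emph{Abelian invariants of satellite knots}, Lecture Notes in Math. 1167, Springer (1985).

\bibitem{lo} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes (1965).

\bibitem{ma} G. Mati\'c, \emph{$SO(3)$--connections and rational homology cobordisms}, J. Differential Geom. 28 (1988).

\bibitem{mc} D. McCoy, \emph{Null-homologous twisting and the algebraic genus}, 2019--20 MATRIX Annals, Springer (2021).

\bibitem{my} H. Murakami, A. Yasuhara, \emph{Four-genus and four-dimensional clasp number of a knot}, Proc. Amer. Math. Soc. 128 (2000).

\bibitem{ow} B. Owens, \emph{On slicing invariants of knots}, Trans. Amer. Math. Soc. 362 (2010).

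\bibitem{ru} D. Ruberman, \emph{Rational homology cobordisms of rational space forms}, Topology 27 (1988).

\bibitem{su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IHES 47 (1977).

\bibitem{vi} O. Viro, \emph{Branched coverings of manifolds with boundary and link invariants, I}, Math. USSR Izv. 7 (1973).

\bibitem{wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc. (1999).

\bibitem{we} J. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. 106 (1977).

\end{thebibliography}

\end{document}
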